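# A near-optimal bound in the Burr–Erdős conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $d$-degenerate graph on $n$ vertices has Ramsey number at most $2^{O(d\log^4 d)}n$. The best previous bound was $2^{O(d^2)}n$. Together with the known lower bound, this shows that the optimal constant in the Burr–Erdős conjecture is $2^{d^{1+o(1)}}$.

## 1. Introduction

The Ramsey number $r(H)$ is the least $N$ such that every red/blue colouring of the edges of $K_N$ contains a monochromatic copy of $H$. A graph is *$d$-degenerate* if its vertices can be ordered so that each has at most $d$ earlier neighbours. Burr and Erdős [1] conjectured that $r(H)\le c_d\,n$ for all $d$-degenerate graphs $H$ on $n$ vertices. Let $c_d$ denote the least such constant.

The special case of maximum degree $\Delta$ is now well understood. Chvátal, Rödl, Szemerédi and Trotter [3] proved linearity. The constant was reduced to $2^{O(\Delta\log^2\Delta)}$ by Graham, Rödl and Ruciński [8], to $2^{O(\Delta\log\Delta)}$ by Conlon, Fox and Sudakov [4], and recently to $2^{O(\Delta)}$ by Draganić and Sudakov [5]. This matches the lower bound of [8, 9], which also gives $c_d\ge 2^{\Omega(d)}$.

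For degenerate graphs, Kostochka and Sudakov [11] and Fox and Sudakov [6] obtained bounds of the form $n^{1+o(1)}$. Lee [12] proved the conjecture with $c_d\le 2^{2^{O(d)}}$ and asked for the true growth rate of $c_d$. Sudakov [14] had conjectured that $c_d\le 2^{O(d)}$. The best known bound is
$$c_d\le 2^{O(d^2)},$$
due to Chen and Lin [2]. As noted in [2], Draganić and Sudakov [5] stated the same bound for large $n$.

We close the gap up to a polylogarithmic factor in the exponent.

**Theorem 1.** *There is an absolute constant $C$ such that the following holds for all $d\ge2$ and $n\ge1$. If $N\ge 2^{Cd\log^4 d}\,n$, then in every red/blue colouring of $K_N$ one colour contains every $d$-degenerate graph on $n$ vertices. In particular,*
$$2^{\Omega(d)}\le c_d\le 2^{O(d\log^4 d)}.$$

Thus $r(H)=n^{1+o(1)}$ whenever $d=o(\log n/(\log\log n)^4)$, whereas the bound of [2] requires $d=o(\sqrt{\log n})$. The theorem can also be inserted into results stated in terms of Ramsey numbers. For instance, Sulser and Trujić [15] showed that Burr's exact formula for $r(F,mH)$, with $H$ connected and $|F|,|H|\le k$, holds once $m\ge 2^{32}k^{10}r(F,H)^2$. For $d$-degenerate $F$ and $H$ this threshold is now at most $2^{O(d\log^4d)}k^{12}$.

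We do not remove the factor $\log^4 d$, so Sudakov's conjecture in its exact form remains open. Our proof is specific to two colours.

### Outline

We split $H$ into layers of bounded degree and rapidly decreasing size, together with a tiny remainder. Each layer is embedded greedily into a *host*, which is a bi-dense set in the spirit of [8]. The remainder is embedded into a *core*, a system of sets of the kind used in [12, 2]. A core may be very small, but so is the remainder.

The difficulty is to connect these sets in one colour. Dependent random choice [7] with $O(d)$ random vertices, which we call *pins*, ensures that almost all tuples adjacent to the pins have many common neighbours in a given host. This says nothing about a much smaller set chosen after the pins. So the sets must be chosen first, and they must survive restriction to the common neighbourhood of the pins. Hosts survive this, but cores in general do not.

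Our main new step, Lemma 8, resolves this. Either we can finish at once, or there is a set $U'$ that is almost complete in red to one large set and almost complete in blue to another, and each of these two sets can carry many layers in its own colour. We then recurse into $U'$ and postpone the choice of colour.

The embedding is adaptive: a vertex in danger of losing its candidates is moved to the core. We analyse this by adapting Lee's moment argument, and finish with a sequential form of the local lemma.

## 2. Notation and scaffolds

Logarithms are to base 2. By increasing $C$, we may assume that $d$ exceeds a large absolute constant. Put $\ell=\lceil\log d\rceil$ and
$$q=d+1,\quad D=5d,\quad t=100d,\quad g=3\ell,\quad s=1000\ell^2,\quad \gamma=d^{-10},\quad \eta=d^{-2}.$$
We use parameters of three orders of magnitude.

- Order $d\ell^3$: $\ \Lambda=22\ell st,\quad \lambda=10^4\Lambda,\quad \kappa=2\lambda,\quad \sigma=3\lambda$.
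- Order $d\ell^4$: $\ J_0=16g\sigma,\quad B=2J_0$.
- Order $d^2\ell^3$: $\ K=20d\Lambda,\quad M=d\lambda$.

It suffices to prove Theorem 1 for $N=2^Bn$. Let $V$ be the vertex set of $K_N$.

The following notions refer to a graph $G$ on $V$, which will always be a colour class. Tuples may have repeated entries. The common neighbourhood of a tuple $Y$ is $\Gamma(Y)$, with $\Gamma(\varnothing)=V$. The *density* of a set $X$ is $2e(X)/|X|^2$, and $\pi_X$ is the uniform probability measure on $X$. A subset $X'\subseteq X$ has *relative size* $|X'|/|X|$. Let
$$Z(S)=\{y\in V:\ |\Gamma(y)\cap S|<\gamma|S|\}.$$
We write $Z_c(S)$ to specify the colour $c$, and $\bar c$ for the other colour.

**Hosts.** A nonempty set $W$ is an *$(L,\tau)$-host* if
$$|Z(S)\cap W|\le 2^{-L-\tau}|W|\quad\text{for all }S\subseteq W\text{ with }|S|\ge 2^{-\tau}|W|.$$
This property is preserved when $L$ or $\tau$ decreases. A subset of $W$ of relative size at least $2^{-\tau'}$ is an $(L,\tau-\tau')$-host.

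**Cores.** Nonempty sets $T_1,\dots,T_q$, not necessarily disjoint, form a *core* if for every $i$
$$\int w_i(Y)^t\,d\nu_i^D(Y)\le 2^{\lambda D},\qquad\text{where } w_i(Y)=\frac{|T_i|}{|T_i\cap\Gamma(Y)|},\quad \nu_i=\sum_{j\ne i}\pi_{T_j}. \tag{1}$$
Here $\nu_i^D$ is the product measure on $D$-tuples. In particular, any $D$ vertices of $\bigcup_{j\ne i}T_j$ have a common neighbour in $T_i$.

**Guards.** Suppose we are given sets $W_1,\dots,W_m$ and possibly a core. The sets *later than* $W_a$ are $W_{a+1},\dots,W_m$ and the sets of the core. A set is *$a$-admissible* if it is a subset of relative size at least $2^{-\kappa}$ of a later set. A tuple $Y$ is *$a$-bad* if $|W_a\cap\Gamma(Y)|<2^{-\lambda}|W_a|$.

A *guard* for $W_a$ is a nonnegative function $\psi_a$, defined on tuples of length at most $D$ with entries in the later sets, such that

- $\psi_a(Y)\ge1$ whenever $Y$ is $a$-bad;
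- $\mathbb E_{y\sim\pi_X}\psi_a(Y,y)\le\psi_a(Y)$ whenever $|Y|<D$ and $X$ is $a$-admissible.

**Scaffolds.** A *scaffold* consists of sets $W_1,\dots,W_m$ with $m\ge0$, *depths* $L_1,\dots,L_m\ge\sigma$ with sum at most $M$, and possibly a core. Put $n_a=2^{-(L_1+\dots+L_{a-1})}n$ and $n_*=n_{m+1}$. We require:

- **(S1)** $W_a$ is an $(L_a,\kappa)$-host and $|W_a|\ge 2^\sigma n_a$.
- **(S2)** If $n_*\ge1$, then the core is present and $|T_i|\ge 2^\sigma n_*$ for all $i$.
- **(S3)** Each $W_a$ has a guard, with $\psi_a(\varnothing)\le 2^{-10M}$ for $a<m$, and $\psi_m(\varnothing)\le 2^{-L_m}$.

Theorem 1 follows from two propositions.

**Proposition 2.** *If $G$ contains a scaffold, then it contains every $d$-degenerate graph on $n$ vertices.*

**Proposition 3.** *In every red/blue colouring of $K_N$, one colour contains a scaffold.*

## 3. Embedding into a scaffold

### 3.1 A sequential local lemma

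Let $F$ be a finite graph and $p\in[0,\infty)^{V(F)}$. For $S\subseteq V(F)$ put
$$\Phi_S(p)=\sum_{I\subseteq S\text{ independent}}\ \prod_{v\in I}(-p_v).$$
Call $p$ *safe* if $\Phi_S(p)>0$ for all $S$. This is Shearer's condition [13], and it implies $p_v<1$ for all $v$. Part (b) below is a form of the rounding argument of Harvey, Srivastava and Vondrák [10, §4.1].

**Lemma 4.** *(a) If $F$ has maximum degree at most $k$, where $k\ge1$, and all $p_v\le 1/(4k)$, then $p$ is safe.*

*(b) Let $p$ be safe and let $Q$ be a clique of $F$. Let $p'$ be a random nonnegative vector that equals $p$ outside $Q$ and satisfies $\mathbb Ep'_v\le p_v$ for $v\in Q$. Then some outcome of $p'$ is safe.*

*Proof.* Write $F[v]$ for the closed neighbourhood of $v$. For $v\in S$,
$$\Phi_S=\Phi_{S-v}-p_v\Phi_{S\setminus F[v]}. \tag{2}$$

(a) We show by induction on $|S|$ that $\Phi_S\ge(1-\frac1{2k})\Phi_{S-v}>0$. At most $k$ applications of the hypothesis give $\Phi_{S-v}\ge\frac12\Phi_{S\setminus F[v]}$. Now apply (2).

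(b) With $U=V(F)$ we have
$$\Phi_U(p')=\Phi_{U\setminus Q}(p)-\sum_{v\in Q}p'_v\,\Phi_{U\setminus F[v]}(p).$$
Hence $\mathbb E\Phi_U(p')\ge\Phi_U(p)>0$. Fix an outcome with $\Phi_U(p')>0$, and multiply its coordinates in $Q$ by $\alpha\in[0,1]$. Then $\Phi_U>0$ for every $\alpha$, and the vector is safe at $\alpha=0$. If it is not safe at $\alpha=1$, take the least $\alpha$ at which some $\Phi_S$ vanishes. All the polynomials are nonnegative there, so (2) gives $\Phi_U\le\Phi_S=0$, a contradiction. ∎

### 3.2 Layers

We now prove Proposition 2. Let $H$ be $d$-degenerate on $n$ vertices. Fix a degeneracy order and a proper colouring $\chi:V(H)\to[q]$. Note that $n\le2^Mn_*$.

To *close* a vertex set, repeatedly add a vertex with at least $2d$ neighbours in it. We use the following fact.

> Suppose a set is built one vertex at a time, and each new vertex is either a *seed* or has at least $2d$ neighbours among the previous ones. Then at least half of its vertices are seeds.

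This holds because a $k$-vertex subgraph of $H$ has at most $dk$ edges.

Let $V_1=V(H)$. For $a\le m$, let $V_{a+1}$ be the closure in $H[V_a]$ of the set of vertices of degree greater than $4d2^{L_a}$ in $H[V_a]$. Then $|V_{a+1}|\le2^{-L_a}|V_a|$, so $|V_a|\le n_a$ for all $a\le m+1$. *Layer $a$* is $V_a\setminus V_{a+1}$. Each of its vertices has at most $4d2^{L_a}$ neighbours in $V_a$ and fewer than $2d$ in $V_{a+1}$.

Put $\Delta=2^{2M}$. At most $2dn/\Delta\le n_*$ vertices of $H$ have degree greater than $\Delta$. Put $\theta_a=2^{-5M}$ for $a<m$, and $\theta_m=1$.

### 3.3 First phase: the core

We find a set $P\subseteq V(H)$ with $|P|\le100n_*$ and an embedding of $H[P]$ into $T_1\cup\dots\cup T_q$ with the following property. Here $Y_v$ lists the images of the embedded neighbours of $v$, in order of embedding.

> $(*)$ Every $v\notin P$ lies in some layer $a\le m$, has degree at most $\Delta$, has fewer than $2d$ neighbours in $P$, and satisfies $\psi_a(Y_v)<\theta_a$.

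If $n_*<1$, take $P=\varnothing$. So assume $n_*\ge1$.

**The process.** Start with $P=\varnothing$ and work in rounds. The seeds of the first round are $V_{m+1}$ and all vertices of degree greater than $\Delta$. In each round, add the seeds to $P$, close $P$ in $H$, and *treat* the new vertices in the degeneracy order.

To treat $v$, put
$$C_v=T_{\chi(v)}\cap\Gamma(Y_v),\qquad w_v=|T_{\chi(v)}|/|C_v|.$$
If more than half of $C_v$ is already used, *abort* the process. Otherwise map $v$ to a uniformly random unused vertex of $C_v$. Call $v$ *dirty* if $w_v>2^{\kappa-1}$. Put $w_v=0$ if $v$ is never treated.

The seeds of the next round are the vertices $v\notin P$ that have a dirty neighbour or satisfy $\psi_a(Y_v)\ge\theta_a$, where $a$ is the layer of $v$. We stop when there are no such vertices.

Until $v$ is treated we have $|Y_v|\le3d$: if $v$ joins $P$ in some round, it has fewer than $2d$ neighbours from earlier rounds and at most $d$ preceding it in its own round. Hence $C_v\neq\varnothing$, by (1). If the process does not abort, then $(*)$ holds at the end.

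**Moments.** We claim that
$$\mathbb E\,w_v^{t/2}\le2^{8M}\quad\text{for every }v. \tag{3}$$
Let $\mathfrak m=\max(1,\max_v\mathbb Ew_v^{t/2})$, which is finite. Fix $v$ and put $i=\chi(v)$.

When $v$ is treated, or when the process ends if that happens first, extend $Y_v$ to a $D$-tuple $\hat Y=(y_1,\dots,y_D)$ using independent uniform vertices of some $T_j$ with $j\neq i$. Put $\omega_r=2w_u$ if $y_r$ is the image of $u$, and $\omega_r=1$ for the added entries. Let $\Omega=\prod_r\omega_r$.

Given the history just before $y_r$ is drawn, $\omega_r$ is known and the law of $y_r$ is at most $\omega_r\nu_i$. Integrating out $y_D,\dots,y_1$ in turn gives
$$\mathbb E\big[w_i(\hat Y)^t/\Omega\big]\le\int w_i^t\,d\nu_i^D\le2^{5M}.$$

The neighbours that can be embedded before $v$ lie in a fixed set of size at most $\Delta$. Indeed, if $\deg v>\Delta$, then $v$ belongs to the first round and there are at most $d$ of them. Summing over this set, we have $\Omega\le2^D(1+\sum_uw_u^{t/2})$, so $\mathbb E\Omega\le2^{D+1}\Delta\mathfrak m$.

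Since $w_v\le w_i(\hat Y)$, the Cauchy–Schwarz inequality gives $(\mathbb Ew_v^{t/2})^2\le2^{5M}\cdot2^{D+1}\Delta\mathfrak m$. Thus $\mathfrak m\le2^{7M+D+1}$, which proves (3).

As $\kappa t/2=100M$, it follows that
$$\mathbb P(v\text{ is dirty})\le\mathbb E\big[w_v\mathbf 1_{v\text{ dirty}}\big]\le 2^{8M-(\kappa-1)(t/2-1)}\le2^{-90M}. \tag{4}$$

**The size of $P$.** The first round has at most $2n_*$ seeds. By (4), the expected number of vertices with a dirty neighbour is at most $2dn2^{-90M}\le n_*$.

Whether a vertex is dirty is known before its image is drawn. If it is not dirty, its image is uniform in a set that is $a$-admissible for every $a$. For $v$ in layer $a$, consider $\psi_a(Y_v)$ until $v$ is treated, and replace it by $0$ as soon as $v$ has a dirty neighbour. This is a nonnegative supermartingale, so it reaches $\theta_a$ with probability at most $\psi_a(\varnothing)/\theta_a$. The expected number of remaining seeds is therefore at most $n2^{-5M}+n_m2^{-L_m}\le2n_*$ (there are none if $m=0$).

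Hence $\mathbb E|P|\le10n_*$, and $|P|\le100n_*$ with probability at least $0.9$.

**The probability of aborting.** Let $\Sigma=\sum_{v\text{ treated}}2/|C_v|$. By (S2) and (4),
$$\mathbb E\Sigma\le\frac{2\,(2^{\kappa-1}\cdot10n_*+n2^{-90M})}{2^\sigma n_*}\le2^{4-\lambda}.$$
So $\Sigma\le0.1$ with probability at least $0.9$.

We have $6D\log N\le6D(2M+\log n_*)\le2^\lambda\sqrt{n_*}$. Thus $|C_v|<6D\log N$ implies $w_v\ge2^\kappa\sqrt{n_*}$. By (3), this happens for some $v$ with probability at most $n2^{-92M}/n_*\le0.1$.

Now fix a set $X\subseteq V$. When $v$ is embedded, its image lies in $X$ with conditional probability at most $2|X|/|C_v|$. So $2^{k}e^{-|X|\Sigma'}$ is a supermartingale, where $k$ counts the used vertices of $X$ and $\Sigma'$ is the current partial sum of $\Sigma$. Therefore
$$\mathbb P(\text{at least half of }X\text{ gets used and }\Sigma\le0.1)\le2^{-|X|/2}e^{|X|/10}\le2^{-|X|/3}.$$
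There are at most $N^D$ sets $T_i\cap\Gamma(Y)$ with $|Y|\le3d$. Summing over those of size at least $6D\log N$ gives a total probability of at most $N^{-D}\le 0.1$.

With positive probability, then, the process does not abort and $|P|\le100n_*$. Fix such an outcome.

### 3.4 Second phase: the hosts

For $a=m,m-1,\dots,1$, we embed the vertices of layer $a$ outside $P$ into $W_a$, in the degeneracy order. For such a vertex $v$, the list $Y_v$ now records only the images of its neighbours in $P\cup V_{a+1}$. It always has length less than $4d$.

Let $F$ be the graph on the vertices outside $P$ in layers $1,\dots,m-1$, with two vertices adjacent if they have a common neighbour in $H-P$. Its maximum degree is at most $\Delta^2$. For $v\in V(F)$ in layer $a$, put $p_v=\psi_a(Y_v)$. By $(*)$ and Lemma 4(a), $p$ is initially safe. We keep it safe.

When we begin layer $a$, each of its unembedded vertices has $\psi_a(Y_v)<1$. This follows from safety if $a<m$, and from $(*)$ if $a=m$. So $Y_v$ is not $a$-bad.

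Let $C_v$ now be the set of vertices of $W_a$ adjacent to the images of all embedded neighbours of $v$. For unembedded $v$ in layer $a$ we maintain
$$|C_v|\ge\gamma^k2^{-\lambda}|W_a|, \tag{5}$$
where $k\le d$ counts the neighbours of $v$ in layer $a$ that have been embedded in this phase. In particular, $|C_v|\ge2^{-\lambda-\Lambda}|W_a|$.

To embed $u$, remove from $C_u$ all used vertices, of which there are at most $101n_a$. Also remove $Z(C_v)$ for every unembedded neighbour $v$ of $u$ in layer $a$. By (S1), the remaining set $X$ satisfies
$$|X|\ge\big(2^{-\lambda-\Lambda}-101\cdot2^{-\sigma}-4d\,2^{-\kappa}\big)|W_a|\ge2^{-\kappa}|W_a|.$$
Every choice in $X$ preserves (5), and $X$ is $a'$-admissible for all $a'<a$. A uniform choice in $X$ changes only the coordinates $p_v$ of neighbours of $u$, and does not increase their expectations. These vertices form a clique of $F$. By Lemma 4(b), some choice keeps $p$ safe.

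This completes the embedding and proves Proposition 2. ∎

## 4. Finding hosts, cores and pins

Fix a red/blue colouring of $K_N$. A nonempty set is *$c$-full* if its density in colour $\bar c$ is at most $\eta$. It is *robustly $c$-full* if all its subsets of relative size at least $2^{-\Lambda}$ are $c$-full.

### 4.1 Hosts

The first lemma is a version of the dichotomy of Graham, Rödl and Ruciński [8].

**Lemma 5.** *Let $c$ be a colour, $L\ge\sigma$ and $|X|\ge2^{3gL}d$. Then $X$ has a subset of relative size at least $2^{-3gL}$ that is either an $(L,\sigma)$-host in colour $c$ or $\bar c$-full.*

*Proof.* Work in colour $c$. Put $\varepsilon=2^{-2L}$ and $b=\varepsilon^g|X|$. Suppose $X$ contains no $(L,\sigma)$-host of size at least $b$.

We claim that for $0\le j\le g$, every $X'\subseteq X$ with $|X'|\ge\varepsilon^{-j}b$ supports a probability measure with atoms at most $1/b$ under which two independent samples are adjacent with probability at most $2^{-j}+2\gamma$.

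For $j=0$, use $\pi_{X'}$. For $j>0$, the set $X'$ is not a host, so there is $S\subseteq X'$ with $|S|\ge2\varepsilon|X'|$ and $|Z(S)\cap X'|\ge\varepsilon|X'|$. Induction gives a measure $\mu_1$ on $Z(S)\cap X'$. At least half of the vertices $x\in S$ satisfy $\mu_1(\Gamma(x))\le2\gamma$, and induction gives a measure $\mu_2$ on these vertices. The measure $(\mu_1+\mu_2)/2$ proves the claim.

For $j=g$ we obtain a measure $\mu$ on $X$ with adjacency probability at most $\eta/8$. Put each $y$ into a set $Q$ independently with probability $b\mu(y)$. By the inequalities of Chebyshev and Markov, with positive probability $|Q|\ge b/2$ and $2e(Q)\le\eta b^2/4$. Such a set $Q$ is $\bar c$-full and large enough. ∎

### 4.2 Cores that survive restriction

A *precore of size $b$ in $X$* is a random object consisting of nonempty sets $T_1,\dots,T_q\subseteq X$, each of size at least $b$, and a tuple $z$ of vertices of $X$, its *pins*, of fixed length at most $qt$. We require that for every fixed $R\subseteq V$, the following holds with probability at least $0.99$.

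> **(P)** If $z\subseteq R$ and $|T_i\cap R|\ge|T_i|/2$ for all $i$, then there is a core $T_1',\dots,T_q'$ with $T_i'\subseteq T_i\cap R$ and $|T_i'|\ge|T_i|/4$.

Part (b) of the next lemma adapts the construction of Chen and Lin [2]. Its hypothesis provides the additional estimate (7), which makes the bound in (1) small enough for our purposes.

**Lemma 6.** *(a) If $Q$ is $c$-full and $|Q|\ge d^2$, then $T_1=\dots=T_q=Q$, with no pins, satisfies (P) in colour $c$ for every $R$.*

*(b) If a nonempty set $X$ has no robustly $\bar c$-full subset of relative size at least $2^{-K}$, then $X$ contains a precore of size $2^{-K}|X|$ in colour $c$.*

*Proof.* (a) Delete from $Q\cap R$ the vertices whose $\bar c$-degree in $Q$ exceeds $4\eta|Q|$. There are at most $|Q|/4$ of these, so the remaining set $T$ has $|T|\ge|Q|/4$. Each vertex of $T$ is joined in colour $c$ to all but at most $4\eta|Q|+1\le20\eta|T|$ vertices of $T$. Taking every $T_i'=T$ gives $w_i\le2$ on $T^D$. The integral in (1) is then at most $2^tq^D\le2^{\lambda D}$.

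(b) Work in colour $c$ and put $\rho=2^{-3\Lambda}$. Call $t$-tuples *blocks*. Two blocks are *joined* if every entry of one is adjacent to every entry of the other.

Let $X'\subseteq X$ have relative size at least $2^{-K}$. Then $X'$ has a subset of relative size at least $2^{-\Lambda}$ and density greater than $\eta$. By two applications of Jensen's inequality, the number of ordered pairs of joined blocks in $X'$ is at least
$$(2^{-\Lambda}|X'|)^{2t}\eta^{t^2}\ge(2\rho|X'|^2)^t.$$
Call a block $z$ in $X'$ *rich* if $|X'\cap\Gamma(z)|\ge\rho|X'|$. At most $(\rho|X'|^2)^t$ joined pairs have a first block that is not rich. Consequently,
$$\begin{gathered}X'\text{ has at least }(\rho|X'|)^t\text{ rich blocks, and the first block is rich}\\ \text{in all but at most a }2^{-t}\text{ fraction of the joined pairs in }X'.\end{gathered}\tag{6}$$

Let $f_k$ count the sequences of $k$ pairwise joined blocks in $X$. Choosing each block to be rich in the common neighbourhood of the previous ones gives $f_{2q}\ge(\rho^{2q}|X|)^{2qt}$. Since $f_q\le|X|^{qt}$, some $k\in(q,2q]$ satisfies $f_k/f_{k-1}\ge(\rho^{4q}|X|)^t$.

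Choose such a sequence $(z_1,\dots,z_k)$ uniformly at random. For distinct $i,j\le q$ put
$$T_i=X\cap\Gamma(z_r:r\ne i),\qquad X_{ij}=X\cap\Gamma(z_r:r\ne i,j).$$
Then
$$\mathbb P(|T_i|<2^{-K}|X|)\le f_{k-1}(2^{-K}|X|)^t/f_k\le2^{-t}.$$
Given the other blocks, $(z_i,z_j)$ is a uniform joined pair in $X_{ij}$, and $T_j=X_{ij}\cap\Gamma(z_i)$. By (6), the probability that $|X_{ij}|\ge2^{-K}|X|$ but $|T_j|<\rho|X_{ij}|$ is at most $2^{-t}$. So with probability at least $1-q^22^{-t}\ge1/2$,
$$|T_j|\ge2^{-K}|X|\quad\text{and}\quad|T_j|\ge\rho|X_{ij}|\qquad\text{for all distinct }i,j\le q. \tag{7}$$
Our precore consists of the sets $T_i$ and the pins $z_1,\dots,z_q$, conditioned on (7).

To verify (P), fix $R$. Put $\tilde\nu_i=\sum_{j\ne i}\pi_{X_{ij}}$ and
$$I_i=\int_{\{Y:\ z_i\subseteq R\cap\Gamma(Y)\}}\left(\frac{|T_i|}{|T_i\cap R\cap\Gamma(Y)|}\right)^t d\tilde\nu_i^D(Y).$$
Before conditioning on (7), the blocks other than $z_i$ determine $T_i$ and $\tilde\nu_i$, and given them $z_i$ is uniform in $T_i^t$. Hence $\mathbb EI_i\le q^D$. After conditioning, Markov's inequality shows that with probability at least $0.99$ all $I_i\le200q^{D+1}$.

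Suppose this holds, along with the hypothesis of (P), and put $T_i'=T_i\cap R$. For $j\ne i$ we have $T'_j\subseteq\Gamma(z_i)$ and $\pi_{T_j'}\le(2/\rho)\pi_{X_{ij}}$. The integral in (1) for the sets $T'_1,\dots,T'_q$ is therefore at most $(2/\rho)^DI_i\le2^{\lambda D}$. ∎

### 4.3 Pins

Let $A_1,\dots,A_k$ be fixed nonempty sets. A *pinning* of them is a random sequence of tuples $x_a\in A_a^t$, $a\le k$, with the following properties, where $x_{<a}=(x_1,\dots,x_{a-1})$.

- **(C1)** Always $x_a\subseteq\Gamma(x_{<a})$ and $|A_a\cap\Gamma(x_{<a})|\ge2^{-\Lambda}|A_a|$.
- **(C2)** If $F\subseteq A_a$ is determined by $x_{<a}$ and always has size at most $2^{-\lambda}|A_a|$, then $\mathbb P(x_a\subseteq F)\le2^{-99M}$.

**Lemma 7.** *Let $k\le s$, and let $\mathcal F_1,\dots,\mathcal F_k$ be families of nonempty sets. Let $S$ be a nonempty set such that every subset of relative size at least $2^{-\Lambda}$ has density at least $\gamma/2$ and contains a member of each $\mathcal F_a$. Then there are sets $A_a\in\mathcal F_a$ inside $S$ that have a pinning.*

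*Proof.* Put $\xi=\gamma/8$ and $\beta=2^{-\Lambda/2}$, so that $\beta\le\xi^{st}$. Suppose we have chosen $A_1,\dots,A_{a-1}$ and a law for $x_{<a}$ such that $X=S\cap\Gamma(x_{<a})$ always has size at least $\xi^{(a-1)t}|S|$.

Let $X^+$ be the set of vertices of $X$ with at least $2\xi|X|$ neighbours in $X$. Since $X$ has density at least $4\xi$, we have $|X^+|\ge2\xi|X|\ge2\beta|S|$. So at least $\beta|S|$ vertices of $S$ lie in $X^+$ with probability at least $\beta$. Choose $A_a\in\mathcal F_a$ among these vertices.

The event $|X^+\cap A_a|\ge\beta|A_a|/2$ has probability at least $\beta/2\ge2^{-\Lambda}$. Condition the law of $x_{<a}$ on this event.

For a uniform $x\in(X^+\cap A_a)^t$, Jensen's inequality gives $\mathbb E|X\cap\Gamma(x)|\ge(2\xi)^t|X|$. So at least a $\xi^t$ fraction of these tuples satisfy $|X\cap\Gamma(x)|\ge\xi^t|X|$. Let $x_a$ be uniform among them. This continues the induction and gives (C1), which is preserved by later conditioning.

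There are at least $(\xi\beta|A_a|/2)^t\ge(2^{-\Lambda}|A_a|)^t$ choices for $x_a$. At this stage the probability in (C2) is thus at most $2^{(\Lambda-\lambda)t}$. The later conditionings multiply it by at most $2^{\Lambda s}$. Since $s\le t$ and $\lambda t=100M$, (C2) follows. ∎

## 5. The main step

Put $J_j=2^jJ_0$, and let $j^*$ be least with $J_{j^*}\ge10K$. Then $1\le j^*\le\ell$ and $J_{j^*}\le20K$.

For $0\le j\le j^*$, let $L_1\le\dots\le L_k$ be the sequence in which each of $\sigma,2\sigma,4\sigma,\dots,2^j\sigma$ occurs $160g$ times. Then $k<s$ and
$$10J_j\le L_1+\dots+L_k\le20J_j,\qquad 4gL_a\le J_0+L_1+\dots+L_{a-1}. \tag{8}$$
A *chain of type $j$ for $U$*, in a given colour, consists of fixed $(L_a,\sigma)$-hosts $A_a\subseteq U$ with $|A_a|\ge2^{-4gL_a}|U|$, for $a\le k$, together with a pinning of them. The entries of the tuples $x_a$ are its *pins*, and $\sum L_a$ is its *depth*.

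**Lemma 8.** *Let $n'\ge1$ and $|U|\ge2^Bn'$. Then for some $j\le j^*$, with $J=J_j$, one of the following holds.*

1. *In some colour, $U$ contains a precore of size $2^{-J_0}|U|$.*
2. *In some colour, $U$ contains a $(3J/4,\sigma)$-host $A$ with $|A|\ge2^{-2\ell}|U|$. Moreover, either $n'<2^{J/4}$, or $A$ contains a precore of size $2^{-J/4}|U|$ in the same colour.*
3. *In some colour $c$, there is a chain of type $j$ for $U$, with pins $x$. There is also a fixed robustly $c$-full set $Q\subseteq U$ with $|Q|\ge2^{-J/4}|U|\ge2^{J_0}$ such that always $|Q\cap\Gamma(x)|\ge2^{-\Lambda}|Q|$.*
4. *There are nonempty sets $U',S_{\rm red},S_{\rm blue}\subseteq U$ with $|U'|\ge2^{-5J}|U|$ such that, for both colours $c$:*
   - *every vertex of $U'$ is joined in colour $c$ to at least $(1-2\gamma)|S_c|$ vertices of $S_c$;*
   - *every subset of $S_c$ of relative size at least $1/2$ contains a chain of type $j$ for $U$ in colour $c$.*

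*Proof.* Put $\sigma_j=2(\ell+1-j)\sigma$. For $0\le j\le j^*$ we have $2\sigma\le\sigma_j\le g\sigma=J_0/16$. Call $A\subseteq U$ *$j$-clean in colour $c$* if
$$|Z_c(S)\cap A|<2^{-J_j}|U|\quad\text{for all }S\subseteq A\text{ with }|S|\ge2^{-\sigma_j}|U|.$$
Take the largest $j\in\{1,\dots,j^*\}$ for which some $A\subseteq U$ with $|A|\ge4^{-j}|U|$ is $j$-clean in some colour. By symmetry, call this colour blue. If there is no such $j$, take $j=0$ and $A=U$.

Call $X\subseteq A$ *large* if $|X|\ge2^{\sigma-\sigma_j}|U|$. Every subset of $A$ of relative size at least $2^{-\Lambda}$ is large. If $j\ge1$, then cleanness shows that
$$\text{every large set is a blue }(3J/4,\sigma)\text{-host.} \tag{9}$$
Indeed, a large set $X$ satisfies $2^{-\sigma}|X|\ge2^{-\sigma_j}|U|$ and $2^{-J}|U|\le2^{-3J/4-\sigma}|X|$.

Assume that outcomes 1 and 2 fail. Then $2^{-J/4}|U|\ge2^{J_0}$. For $j=0$ this follows from $B=2J_0$. For $j\ge1$ it follows from $n'\ge2^{J/4}$.

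By Lemma 6(a), $A$ therefore has no blue-full subset of size at least $2^{-J/4}|U|$. If $j=0$, it has no such red-full subset either.

**Claim.** *In each colour, every large set $X$ has density at least $\gamma/2$ and contains an $(L,\sigma)$-host of size at least $2^{-4gL}|U|$ for every $L\in[\sigma,2^j\sigma]$.*

For blue with $j\ge1$, this follows from (9), taking $X$ itself as the host and $S=X$ for the density bound. In all other cases, $X$ has no subset of size at least $2^{-J/4}|U|$ that is full in the opposite colour. So $X$ has density greater than $\eta$. Lemma 5 supplies the host, because
$$2^{-3gL}|X|\ge2^{-4gL}|U|\ge2^{-J/4}|U|.$$
This proves the claim.

**Case $j=j^*$.** Here $K+\sigma_j\le J/4$. Every large set must contain a robustly red-full set of size at least $2^{-J/4}|U|$, since otherwise Lemma 6(b) gives outcome 2 in blue.

Apply Lemma 7 in red with $S=A$. Use the families of hosts required for a chain of type $j$, followed by the family of robustly red-full sets of size at least $2^{-J/4}|U|$. Let $Q$ be the last set obtained, and discard its pins. This is outcome 3.

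**Case $j<j^*$.** Fix a colour $c$. By maximality of $j$, no $A'\subseteq A$ with $|A'|\ge|A|/4$ is $(j+1)$-clean in colour $\bar c$. So every such $A'$ contains a set $S$ with
$$|S|\ge2^{-\sigma_{j+1}}|U|\quad\text{and}\quad|Z_{\bar c}(S)\cap A'|\ge2^{-2J}|U|.$$
Removing these sets $Z_{\bar c}(S)$ from $A$ one after another, we cover at least three quarters of $A$ by at most $2^{2J}$ of them.

Do this for both colours. At least half of $A$ is covered both times. So there are sets $S_{\rm red},S_{\rm blue}\subseteq A$, each of size at least $2^{-\sigma_{j+1}}|U|$, such that
$$U'=A\cap Z_{\rm blue}(S_{\rm red})\cap Z_{\rm red}(S_{\rm blue})$$
has size at least $2^{-4J}|A|/2\ge2^{-5J}|U|$.

Each vertex of $U'$ has at least $(1-\gamma)|S_c|-1\ge(1-2\gamma)|S_c|$ neighbours in $S_c$ in colour $c$. Since $\sigma_{j+1}=\sigma_j-2\sigma$, all subsets of $S_c$ of relative size at least $2^{-\Lambda-1}$ are large. The claim and Lemma 7 now give the required chains. This is outcome 4. ∎

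## 6. Proof of Proposition 3

### Step 1: choosing the colour

We construct sets $V=U_1\supseteq U_2\supseteq\cdots$ and numbers $0=h_1<h_2<\cdots$ such that, with $n_i'=2^{-h_i}n$,
$$|U_i|\ge2^{-h_i/2}N=2^{B+h_i/2}n_i'. \tag{10}$$
At stage $i$ we do the first of the following that applies.

- If $n_i'<1$, stop. Choose either colour, and let the *final piece* be empty.
- If $h_i\ge2K$, stop. By (10), $2^{-K}|U_i|\ge2^Bn_i'$. If $U_i$ has a robustly red-full subset of relative size at least $2^{-K}$, apply Lemma 6(a), and otherwise apply Lemma 6(b). Either way we get a precore of size $2^Bn_i'$ in some colour. This is the final piece.
- Otherwise apply Lemma 8 to $U_i$ and $n_i'$. In outcomes 1–3, stop, and let the final piece be the structure found. In outcome 2, give $A$ the depth $J/4$. In outcome 3, use the precore $T_1=\dots=T_q=Q\cap\Gamma(x)$, which is valid by Lemma 6(a).

In the remaining case, outcome 4, we continue. Put $U_{i+1}=U'$, record $j$, $S_{\rm red}$ and $S_{\rm blue}$, and let $h_{i+1}-h_i$ be the depth of a chain of type $j$. This depth is at least $10J_j$, so (10) is preserved.

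Suppose we stop at stage $k+1$. Let $c$ be the colour of the final piece, and work in this colour from now on. For $i\le k$, let $S_i$ be the set $S_c$ recorded at stage $i$. *Piece $i$* will be a chain for $U_i$, of the recorded type, inside $S_i$. Piece $k+1$ is the final piece.

The total depth of all pieces is at most $2K+20J_{j^*}\le402K\le M$. So the total number $m$ of hosts is at most $M/\sigma\le d$. Number the hosts $A_1,\dots,A_m$ in order, with depths $L_1,\dots,L_m$, and define $n_a$ and $n_*$ as in Section 2. By (8) and (10), whichever chains we choose,
$$|A_a|\ge2^{J_0}n_a\quad\text{for all }a. \tag{11}$$
If $n_*\ge1$, then the final piece has a precore. By (10) and the sizes in Lemma 8, this precore has size at least $2^{J_0}n_*$.

### Step 2: making the pieces compatible

The *items* of a piece are the following random nonempty sets, where present:

- its pins, regarded as singletons;
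- for each host of its chain, the intersection of that host with the common neighbourhood of the earlier pins of the same chain;
- the host $A$ of outcome 2;
- the sets $T_1,\dots,T_q$ of its precore.

There are at most $d^3$ items in all. For an item $I$, put $\bar\pi_I=\mathbb E\pi_I$, a fixed probability measure.

We choose the chains in the order $i=k,\dots,1$. Suppose the later pieces have been specified as probability distributions. Their items lie in $U_{i+1}$. Hence the average over $x\in S_i$ of
$$\phi_i(x)=\sum_{I\text{ in a later piece}}\bar\pi_I(V\setminus\Gamma(x))$$
is at most $2\gamma d^3$. At least half of $S_i$ satisfies $\phi_i\le4\gamma d^3$. We take piece $i$ to be a chain inside this subset, as outcome 4 allows.

Now sample all pieces independently. Let $R_i$ be the common neighbourhood of all pins of pieces $1,\dots,i-1$. There are at most $d^3$ pins, so independence gives
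$$\mathbb E\sum_i\ \sum_{I\text{ in piece }i}\pi_I(V\setminus R_i)\le d^3\cdot4\gamma d^3=4d^{-4}.$$
Let $\mathcal E$ be the event that every item of every piece $i$ has at least half of its vertices in $R_i$. Then $\mathbb P(\mathcal E)\ge0.99$. On $\mathcal E$, all pins of piece $i$ lie in $R_i$.

The set $R_{k+1}$ is independent of the final piece. So if there is a precore, (P) holds for $R=R_{k+1}$ with probability at least $0.99$. Together with $\mathcal E$, this gives a core $T_1',\dots,T_q'$ satisfying (S2).

Let $W_a$ be the set of vertices of $A_a$ adjacent to the pins of all of $A_1,\dots,A_{a-1}$. On $\mathcal E$, property (C1) gives $|W_a|\ge2^{-\Lambda-1}|A_a|$. So $W_a$ is an $(L_a,\kappa)$-host, and (11) gives (S1).

It remains to construct the guards. We verify their defining properties on the event that $\mathcal E$ holds and, if there is a precore, (P) holds.

### Step 3: guards for hosts in chains

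Assign a *base* to each host and each core set. The base of $W_a$ is $A_a$. The base of $T_i'$ is $Q$ in outcome 3, and is the precore set $T_i$ otherwise. Every base is either fixed or determined by a final piece that contains no chain. Thus the bases are independent of the pins of all chains. Each set has relative size at least $2^{-\Lambda-2}$ in its base.

Let $A_a$ belong to a chain, and let $x_a$ be its tuple of pins. Let $\mu$ be the sum of the uniform measures on the bases of the sets later than $W_a$. Its total mass is at most $3d$. Let $\mu_a$ be the restriction of $2^\sigma\mu$ to $\Gamma(x_a)$, and define
$$\psi_a(Y)=\mu_a^{D-|Y|}\{Y':\ (Y,Y')\text{ is }a\text{-bad}\}.$$

Every later set lies in $\Gamma(x_a)$, and $\kappa+\Lambda+2\le\sigma$. So $\pi_X\le\mu_a$ for every $a$-admissible set $X$. This gives the averaging property of a guard. It also shows that $\mu_a$ has mass at least $1$ whenever there is a later set. Bad tuples are nonempty and remain bad when extended, so $\psi_a(Y)\ge1$ for every $a$-bad tuple $Y$ with entries in the later sets. Hence $\psi_a$ is a guard.

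To bound $\psi_a(\varnothing)$, condition on all pieces except the one containing $A_a$. This fixes $\mu$. For a fixed $Y\in V^D$, put $F_Y=W_a\cap\Gamma(Y)$ if $Y$ is $a$-bad, and $F_Y=\varnothing$ otherwise. This set is determined by the earlier pins of the chain, and $|F_Y|\le2^{-\lambda}|A_a|$.

On $\mathcal E$ we have $x_a\subseteq W_a$. So if $Y$ is $a$-bad and $Y\subseteq\Gamma(x_a)$, then $x_a\subseteq F_Y$. By (C2),
$$\mathbb E\big[\psi_a(\varnothing)\mathbf 1_{\mathcal E}\big]\le(3d\,2^\sigma)^D\,2^{-99M}\le2^{-83M}.$$
By Markov's inequality and a union bound, we can fix an outcome in which $\mathcal E$ holds, (P) holds if there is a precore, and $\psi_a(\varnothing)\le2^{-10M}$ for every host in a chain.

### Step 4: the guard in outcome 2

The only possible host outside a chain is $A_m=A$ from outcome 2. It has depth $L_m=J/4$, and $|W_m|\ge|A|/2$. Call $Y$ *good* if $|W_m\cap\Gamma(Y)|\ge\gamma^{|Y|}|W_m|$. Define
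$$\psi_m(Y)=\begin{cases}(D-|Y|)\,2^{-J/2}&\text{if }Y\text{ is good},\\ 1&\text{otherwise.}\end{cases}$$
Then $\psi_m\le1$ everywhere. Since $\gamma^D\ge2^{-\Lambda}$, an $m$-bad tuple is not good, and so has $\psi_m=1$.

Let $Y$ be good, with $|Y|<D$. Then $|W_m\cap\Gamma(Y)|\ge2^{-\sigma}|A|$. As $A$ is a $(3J/4,\sigma)$-host, at most $2^{-3J/4-\sigma}|A|$ vertices $y\in A$ make $(Y,y)$ not good. Every $m$-admissible set is a subset of $A$ of size at least
$$2^{-\kappa-2-J/4}|A|\ge2^{-\sigma-J/4}|A|.$$
So a uniform vertex of such a set destroys goodness with probability at most $2^{-J/2}$. Hence $\psi_m$ is a guard, and $\psi_m(\varnothing)=D2^{-J/2}\le2^{-L_m}$.

This establishes (S3) and proves Proposition 3. ∎

Propositions 2 and 3 show that for $N=2^Bn$, one colour contains every $d$-degenerate graph on $n$ vertices. Since $B=O(d\log^4d)$, Theorem 1 follows. ∎
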